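\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\title{Local constants for ramified symplectic $L$-functions modulo squares.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
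\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\begin{document}

\maketitle

\section{Introduction}

This note establishes a product formula for the square class of the central value of a symplectic $L$-function over a function field, with arbitrary ramification.

Fix a finite field $k$ with $q$ elements and odd characteristic $p$, and a finite field $\Lambda$ of odd characteristic $\ell\ne p$. We write $\Lambda^\times/2$ for the group of square classes. A \emph{symplectic sheaf} is a lisse sheaf $V$ of $\Lambda$-vector spaces, of constant rank $2r$, with a perfect alternating pairing $V\times V\to\Lambda(1)$.

\begin{theorem}\label{main}
To a local field $F$ containing $k$, a symplectic sheaf $V$ on $\Spec F$ and a trivialisation $\beta$ of $c(V)$, one can attach a class $e(V,\beta)\in\Lambda^\times/2$. It depends only on the isomorphism class of $(F,V,\beta)$ over $k$ and has the following properties.
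\begin{enumerate}
\item[(i)] Let $X$ be a smooth projective curve over $k$, $S$ a finite set of closed points and $V$ a symplectic sheaf on $U=X\setminus S$. For any trivialisations $\beta=(\beta_v)_{v\in S}$,
$$L^*(V)=q^{r\chi(X,\cO_X)}\,\CS(V,\beta)\prod_{v\in S}e(V_v,\beta_v).$$
\item[(ii)] If $V$ and $\beta$ are unramified, then $e(V,\beta)=1$.
\item[(iii)] One has $e(V\oplus V',\beta+\beta')=e(V,\beta)\,e(V',\beta')$.
\item[(iv)] Let $V^a$ denote $V$ with its pairing multiplied by $a\in\Lambda^\times$, and let $w(V)=\pm1$ be the local root number of $V$. Then
$$e(V^a,\beta)=a^{(1-w(V))/2}\,e(V,\beta).$$
\end{enumerate}
\end{theorem}

Here $L^*(V)$ is the square class of the central value $L(V,1)$, where $L(V,T)=\prod_x\det(1-T^{\deg x}\Fr_x|V^{I_x})^{-1}$. A spinor norm gives it a meaning even when Frobenius has the eigenvalue $1$ on cohomology. The class $c(V)$ is the characteristic class coming from the non-zero element of $H^3(\Sp_{2r}(\Lambda),\Z/2)$. Over a local field it vanishes, and it has two trivialisations. The term $\CS(V,\beta)$ is the integral of $c(V)$ over $U$ relative to $\beta$, an arithmetic Chern--Simons invariant in the sense of Kim \cite{kim}. Precise definitions are in Section \ref{defect}.

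When $U$ is affine, $c(V)$ has a trivialisation $b$ on all of $U$, and (i) becomes
\begin{equation}\label{pure}
L^*(V)=q^{r\chi(X,\cO_X)}\prod_{v\in S}e(V_v,b_v).
\end{equation}
This has a consequence in which no characteristic class appears. It is an analogue, in every rank, of Waldspurger's theorem on quadratic twists of modular forms \cite{wald}.

\begin{corollary}\label{twists}
Suppose that $X$ is geometrically connected and $S\ne\emptyset$. For a quadratic character $\eta$ of $\Gal(k(X))$ with conductor of degree $d$, the class $q^{rd/2}L^*(V\otimes\eta)$ depends only on $V$ and on the local components $(\eta_v)_{v\in S}$.
\end{corollary}

The problem comes from Abdurrahman and Venkatesh \cite{av}, who discovered formula (i) for $S=\emptyset$. They proved it when the geometric monodromy group is $\Sp_{2r}(\Lambda)$, $|\Lambda|\equiv\pm1$ and $q\equiv1$ modulo $8$, and $q$ is a square modulo $\ell$ and prime to $|\Sp_{2r}(\Lambda)|$. In \cite[\S1.3]{av} they ask for a ramified version, in which the defect of their formula would be a product of local invariants refining the local $\varepsilon$-factors, and they predict a link with Kim's invariants. Theorem \ref{main} answers this question, wild ramification included, without any of the above hypotheses. We do not treat $p=2$ or number fields, and we do not claim that (i)--(iv) determine the constants.

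Our proof of Proposition \ref{top} uses an argument of Barge and March\'e \cite{bm}. To control the intersection form of a $G$-cover of a surface, they show that its Witt class is a bordism invariant and then compute on a few $2$-groups. We prove Theorem \ref{main} by studying curves with prescribed boundary, in four steps which occupy Sections \ref{bordism} to \ref{constants}.

\begin{enumerate}
\item By bordism, the spinor norm of a mapping class is a function on $H_3(\Sp_{2r}(\Lambda))$, which one evaluates on a quaternion group. As $H_2(\Sp_{2r}(\Lambda))=0$ for $r\ge 2$, a local system with full monodromy on a surface of large genus is determined by its boundary.
\item We deduce that, in characteristic $0$ and large genus, the defect of the unramified formula depends only on the boundary.
\item We deform any curve with any symplectic sheaf to this situation. A wild point splits into several tame ones, and the defect changes by a local term.
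\item We define the local constants by filling each local datum with a curve, and we compare them with root numbers.
\end{enumerate}

Several ideas are borrowed. Proposition \ref{top} is a case of the topological theorem of \cite{av}; we include a proof as it is short over a finite field. Its use on a moduli space of covers also comes from \cite{av}, where it is credited to Sawin. Lemma \ref{stable} adapts arguments of Livingston \cite{liv} and Dunfield--Thurston \cite{dt}. Lifting a wild cover at the cost of extra branch points is an idea of Garuti \cite{garuti}; we need a version in which the residue field grows only by odd degrees.

\section{The defect $\delta$}\label{defect}

\subsection{Spinor norms}
Let $H$ be a $\Lambda$-vector space with a non-degenerate symmetric form. The spinor norm $\sn:O(H)\to\Lambda^\times/2$ is the homomorphism sending the reflection in $v$ to $\langle v,v\rangle$. We put $\zeta(g)=2^{\dim H}\sn(-g)$. The following facts are classical, see \cite{zass} and \cite[Chapter 11]{taylor}.
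\begin{itemize}
\item If $1-g$ is invertible, then $\zeta(g)=\det(1-g)$.
\item If $(1-g)H$ has even dimension, then $\sn(g)$ is the determinant of the Wall form $((1-g)x,(1-g)y)\mapsto\langle x,(1-g)y\rangle$.
\item If $g$ preserves a totally isotropic subspace $R$, then $\sn(g)=\sn(g|R^\perp/R)\det(g|R)$.
\end{itemize}
Hence, if $g$ preserves a subspace $I$ and $R=I\cap I^\perp$,
\begin{equation}\label{glue}
\sn(g)=\sn(g|I/R)\,\sn(g|I^\perp/R)\,\det(g|R).
\end{equation}
The same holds for $\zeta$, with $\det(-g|R)$ as last factor.

\subsection{The class $c$ and its trivialisations}
Cohomology has coefficients in $\Z/2$ unless others are shown, and we identify $\Z/2$ with $\Lambda^\times/2$. Put $G=G_r=\Sp_{2r}(\Lambda)$. By \cite{fp}, we have $H^1(G)=H^2(G)=0$ and $H^3(G)=\Z/2$, and the generator $c$ restricts to the generator of $H^3(G_1)$. It therefore restricts to $c+c$ on $G_r\times G_{r'}\subset G_{r+r'}$. For $r\ge2$ the group $G$ is perfect and $H_2(G,\Z)=0$, see \cite{steinberg}.

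We need more base fields than the finite ones. Call a field \emph{admissible} if it is perfect, of characteristic different from $2$ and $\ell$, of cardinality at most that of $\C$, and if its absolute Galois group is procyclic with infinite Sylow $2$-subgroup. An extension of such fields is \emph{admissible} if it induces an isomorphism of these Sylow subgroups. Until Section \ref{finite}, $k$ is any admissible field. We denote by $\sigma$ a generator of $\Gal(k)$ and by $\nu\in\Lambda^\times/2$ the class of its action on $\Lambda(1)$. If $k$ is finite, $\nu$ is the class of $q$.

Let $V_0=\Lambda\oplus\Lambda(1)$. A symplectic sheaf $V$ on a $k$-scheme $Y$ is a map from $Y$ to the classifying stack $B_r$ of the finite \'etale group $\Sp(V_0^{\oplus r})$. The cohomology of $B_r$ is that of $G\rtimes\Gal(k)$. Thus $H^2(B_r)=0$ and $H^3(B_r)$ has a single non-zero element, again denoted by $c$. Its pull-back to $Y$ is $c(V)$.

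A \emph{trivialisation} is a lift of $c$ to the relative group $H^3(B_r,Y)$. If $c(V)=0$, trivialisations form a torsor under $H^2(Y)$. Over a field, they are the Galois $2$-cochains bounding the pull-back of a fixed cocycle for $c$, modulo coboundaries.

As $H^2(B_r\times_kB_{r'})=0$, trivialisations $\beta,\beta'$ for $V,V'$ have a well-defined sum, which is a trivialisation for $V\oplus V'$. The operation $V\mapsto V^a$ is an automorphism of $B_r$. It necessarily fixes $c$, so it identifies the trivialisations for $V$ and for $V^a$.

For $F=\kappa(\!(t)\!)$ with $\kappa/k$ finite, $H^3(F)=0$ and $H^2(F)=H^1(\kappa)=\Z/2$. So there are two trivialisations. If $V$ is unramified, exactly one of them comes from $\kappa$, and we call it unramified.

\subsection{Global data and their boundaries}
\begin{definition}
A local datum is a triple $D=(Y,V,\beta)$, where $Y$ is a finite disjoint union of spectra of fields $F$ as above, $V$ is a symplectic sheaf on $Y$ and $\beta$ is a trivialisation.

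A global datum consists of a smooth projective curve $X$ over $k$, possibly disconnected, a finite set $S$ of closed points, a symplectic sheaf $V$ on $U=X\setminus S$ and a trivialisation $\beta$ on $Y=\coprod_{v\in S}\Spec F_v$. Its boundary is $(Y,V|_Y,\beta)$. It is full if $X$ is geometrically connected and the geometric monodromy group is $G$.
\end{definition}

Let $j:U\to X$ be the inclusion. A bar denotes base change to an algebraic closure. The space $H(V)=H^1(\bar X,j_*V)$ is the image of $H^1_c(\bar U,V)$ in $H^1(\bar U,V)$. The cup product gives it a non-degenerate symmetric form, invariant under $\sigma$. We set
$$L^*(V)=\zeta(\sigma|H(V))\,\det(-\sigma|H^0(\bar U,V))\in\Lambda^\times/2.$$
This is a constant times a quadratic character of $\sigma$, so it does not depend on the generator. Suppose that $k$ is finite and that the geometric Frobenius $\Fr$ has no eigenvalue $1$ on $H^0$ and $H^1$. As $H^2(\bar X,j_*V)$ is dual to $H^0$, the trace formula shows that $L^*(V)$ is the class of $L(V,1)$.

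The trivialisation $\beta$ pulls back to a class in $H^3(U,Y)=H^3(X,j_!\Z/2)$. We define $\CS(V,\beta)$ as its image under
$$H^3(X,j_!\Z/2)\to H^1(k,H^2(\bar X))\xrightarrow{\ \tr\ }H^1(k)=\Z/2.$$
It is trivial if $\beta$ extends to $U$, whence \eqref{pure}. It changes when one $\beta_v$ is changed, because the corestriction $H^1(\kappa)\to H^1(k)$ is bijective. The \emph{defect} of the global datum is
$$\delta(X,V,\beta)=L^*(V)\,\nu^{r\chi(X,\cO_X)}\,\CS(V,\beta).$$
It is multiplicative for disjoint unions and direct sums. It is unchanged by an admissible extension of $k$, or by adding to $S$ an unramified point with its unramified trivialisation.

\begin{lemma}\label{constant}
Take $S=\emptyset$. Then $\delta=1$ if $V=V_0$, and also if $X=\PP^1_\kappa$ and $V$ comes from $\Spec\kappa$.
\end{lemma}
\begin{proof}
In both cases $c(V)=0$. The space $H^0(\bar X,V)$ is symplectic with values in $\Lambda(1)$, so it contributes $\nu^{rh^0(\cO_X)}$ to $L^*(V)$. In the second case $H(V)=0$. In the first, $H(V)$ has the invariant Lagrangian $H^1(\bar X,\Lambda)$, on which $-\sigma$ has determinant $\nu^{h^1(\cO_X)}$.
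\end{proof}

From now on we assume $r\ge2$. We return to $r=1$ in Section \ref{end}.

\section{A bordism argument}\label{bordism}

In this section manifolds are compact and oriented, and $V$ is a local system with fibre $\Lambda^{2r}$ and structure group $G$. We use that $\Omega_i(BG)=H_i(G,\Z)$ for $i=2,3$.

\subsection{The spinor norm of a mapping class}
\begin{proposition}[Abdurrahman--Venkatesh]\label{top}
Let $\Sigma$ be a closed connected surface with $H_0(\Sigma,V)=0$. Let $f$ be an orientation-preserving automorphism of $(\Sigma,V)$, with mapping torus $M_f$. Then $\sn(f|H^1(\Sigma,V))=\langle c,[M_f]\rangle$.
\end{proposition}

\begin{proof}
We use the Reidemeister torsion $\tau$ of a complex with based homology, with its multiplicativity and duality \cite{milnor1,milnor2}. The chain groups are based by symplectic bases of the fibres. All chain and homology groups will have even dimension, hence so will all groups of cycles and boundaries. Consequently no sign arises from ordering or orienting cells, or from permuting blocks of a basis.

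Consider closed $3$-manifolds $M$ with $H_0(M,V)=0$. They represent all of $\Omega_3(BG)$, as one sees by adding copies of $S^1\times S^2$. If $\dim H_1(M,V)$ is even, we compute $\tau(M)$ with dual bases of $H_1$ and $H_2$. Its square class does not depend on these bases.

\medskip
{\bf Bordism invariance.} Suppose that $M=\partial W$ over $BG$. After surgery, $W$ is connected and $\pi_1(W)=G$. The central element $-1$ acts on $V$ by $-1$, so $H_0(W,V)=H_1(W,V)=0$. By duality, the homology sequence of the pair reduces to
$$0\to H_2(M,V)\to H_2(W,V)\to H_2(W,M;V)\to H_1(M,V)\to0.$$
The space $H_2(W,V)$ has dimension $2r\chi(W)$. Its intersection form is alternating, with radical $H_2(M,V)$. Hence $\dim H_1(M,V)$ is even.

Complete a basis of the radical by a symplectic basis of a complement, and give the last two terms the dual bases. The sequence then has torsion $1$. Thus $\tau(W)=\tau(M)\tau(W,M)$, while $\tau(W,M)=\tau(W)^{-1}$ by duality. So $\tau(M)$ is a square.

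\medskip
{\bf The quaternion group.} Let $Q$ be a Sylow $2$-subgroup of $G_1$. It is a generalized quaternion group whose order $4n$ is the $2$-part of $|\Lambda|^2-1$. Map $Q$ to $G_1\times G_{r-1}$ by the inclusion and by a surjection $Q\to\{\pm1\}$. Take $M=S^3/Q$, which is acyclic for $V$.

The class $c$ of $G_1$ is non-zero on $Q$ by transfer, hence on $M$. The class $c$ of $G_{r-1}$ vanishes on $\{\pm1\}$, because this subgroup lies in a $\Z/4$ and $H^3(\Z/4)\to H^3(\Z/2)$ is zero. So $\langle c,[M]\rangle\neq0$.

The second summand of $V$ is an even number of copies of a sign character, so its torsion is a square. For the first, use the Seifert fibration of $M$. The regular fibre acts by $-1$ and the three exceptional fibres have orders $4,4,2n$ in $Q$. The complement of these fibres contributes $4^{\pm1}$, and a solid torus with core $g$ contributes $(2-\tr g)^{\mp1}$. Modulo squares we get $\tau(M)=2-\tr g$ with $g$ of order $2n$. This is $(\xi+\xi^{-1})^2$ for a root of unity $\xi$ of order $4n$. It is not a square in $\Lambda$, since $|\Lambda|\not\equiv\pm1\pmod{4n}$.

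Now $c$ is the only non-zero homomorphism $H_3(G,\Z)\to\Z/2$. The parity of $\dim H_1(M,V)$ is a homomorphism vanishing on $S^3/Q$, so it always vanishes. Then $\tau$ is defined on all of $H_3(G,\Z)$, and the example gives $\tau=c$.

\medskip
{\bf Mapping tori.} Put $H=H_1(\Sigma,V)\simeq H^1(\Sigma,V)$. Since $H_2(G,\Z)=0$, the surface bounds over $BG$, so $H$ has a Lagrangian. Its dimension $-2r\chi(\Sigma)$ is divisible by $4$, so its determinant is a square. By the Wang sequence, $\tau(M_f)^{\pm1}$ is the torsion of
$$0\to\ker(1-f)\to H\xrightarrow{1-f}H\to H/(1-f)H\to0,$$
where the end terms are dual through the form of $H$. Choose a basis $(x_i,u_j)$ of $H$ such that $(x_i)$ is a basis of the kernel, and choose $y_i$ with $\langle x_i,y_{i'}\rangle=\delta_{ii'}$. The torsion compares the bases $(x_i,u_j)$ and $(y_i,(1-f)u_j)$. The matrix of pairings between them is block triangular. Its diagonal blocks are the identity and the Wall form, whose dimension is even. Hence $\tau(M_f)=\sn(f)$.
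\end{proof}

The example $S^3/Q$ and \cite[Theorem 2.1]{av} also show that the \'etale Chern class used in \cite{av} is non-zero, hence equal to $c$.

\subsection{Surfaces with a given boundary}
\begin{lemma}\label{stable}
Let $\Gamma$ be a finite perfect group with $H_2(\Gamma,\Z)=0$. Fix a $\Gamma$-torsor on a non-empty closed $1$-manifold $C$. Let $E_g$ be the set of connected surfaces of genus $g$ with boundary $C$, equipped with an extension of the torsor with monodromy group $\Gamma$, up to isomorphism relative to $C$. For $g$ large, $E_g$ has exactly one element.
\end{lemma}
\begin{proof}
The set $E_g$ is finite. It is non-empty for large $g$ since $\Gamma$ is perfect.

A tube attached with both feet in a small disc has a label in $\Gamma$, namely the holonomy along it. Dragging one foot around a loop multiplies the label by the holonomy of that loop. Attaching a tube labelled $1$ defines a map $s:E_g\to E_{g+1}$.

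Put $n=|\Gamma|$. We claim that $s$ is onto when $g\ge n(n+1)$. A subsurface of genus $n$ contains based loops $a_1,\dots,a_n$ such that every product $a_ia_{i+1}\cdots a_j$ is represented by a simple curve not separating it. Two of the $n+1$ elements $1,a_1,\dots,a_1\cdots a_n$ have the same image in $\Gamma$, so one of these curves has trivial holonomy. Using $n+1$ disjoint subsurfaces, we see that our surface is obtained by attaching $n+1$ labelled tubes to a connected surface. Two labels are equal. Sliding one of these tubes over the other produces the label $1$, as claimed. Since the sets are finite, $s$ is bijective for large $g$.

Now take $\Sigma,\Sigma'\in E_g$. The closed surface $\Sigma\cup_C-\Sigma'$ bounds a connected $3$-manifold over $B\Gamma$. View it as a cobordism relative to $C$ with handles of index $1$ and $2$ only. Its middle level is obtained from either end by attaching labelled tubes. As the monodromy is surjective, all labels can be made trivial. Hence $s^m\Sigma=s^m\Sigma'$ for some $m$, and the lemma follows.
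\end{proof}

\section{Curves of large genus in characteristic $0$}

\begin{proposition}\label{large}
Let $D$ be a non-empty local datum over an admissible field $K$ of characteristic $0$. For $g$ large, the following hold.
\begin{enumerate}
\item[(a)] Two full global data of genus $g$ with boundary isomorphic to $D$ have the same defect.
\item[(b)] There is an admissible extension $K'/K$, with $\Gal(K')\to\Gal(K)$ onto, over which $D$ is the boundary of a global datum. Two local data on the same $Y$ can be realised in this way on the same curve.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $\bar K$ in $\C$. Choose uniformisers on $Y$, and let $S$ be the spectrum of the product of the residue fields. Let $\mathcal M$ be the moduli variety of curves of genus $g$ with an embedding of $S$ and a nowhere zero tangent vector along $S$. It is smooth and geometrically connected over $K$.

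Fix a geometric point of $\mathcal M$. Let $\Sigma$ be the real blow-up of the corresponding complex curve at the marked points. Let $\Pi$ be its profinite fundamental groupoid, based at the tangent vectors, and $\partial\Pi$ that of $\partial\Sigma$. We use the following standard facts \cite[\S15]{deligne2}, \cite{oda}. The group $P=\pi_1(\mathcal M)$ is an extension of $\Gal(K)$ by the profinite completion of $\Mod(\Sigma)$, the mapping class group relative to the boundary. It acts continuously on $(\Pi,\partial\Pi)$, extending the usual action of $\Mod(\Sigma)$. At a point of $\mathcal M$ this induces the Galois action on the groupoid of the fibre. The action on $\partial\Pi$ factors through $\Gal(K)$, and $\partial\Pi\rtimes\Gal(K)$ is the fundamental groupoid of $Y$.

Thus $P$ acts on the finite set $E$ of symplectic representations of $\Pi$ which extend $V|_{\partial\Pi}$ and have monodromy group $G$. By Lemma \ref{stable}, $E$ is a single $\Mod(\Sigma)$-orbit for large $g$. Fix $\rho\in E$. Its stabiliser $P_\rho$ is open and maps onto $\Gal(K)$.

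For (b), choose an element of $P_\rho$ above $\sigma$ and lift it to the absolute Galois group of the function field of $\mathcal M$. Let $K'$ be the fixed field of the lift. Then $\rho$ descends to a symplectic sheaf on the generic curve over $K'$, with the required boundary. For two local data, apply the same argument to $G_r\times G_{r'}$, which also satisfies the hypotheses of Lemma \ref{stable}.

For (a), we construct two continuous characters $P_\rho\to\Z/2$. The representation $\rho$ extends to $\Pi\rtimes P_\rho$. The first character is the spinor norm of the resulting action on
$$H=\operatorname{Im}\big(H^1(\Pi,\partial\Pi;\rho)\to H^1(\Pi,\rho)\big).$$
On $\partial\Pi\rtimes P_\rho$ the representation is pulled back from $Y$. So $\beta$ defines a class in $H^3(\Pi\rtimes P_\rho,\partial\Pi\rtimes P_\rho)$. The second character $\mu$ is its image in $H^1(P_\rho,H^2(\Pi,\partial\Pi))=H^1(P_\rho)$, given by the Hochschild--Serre spectral sequence.

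Let $f\in\Mod(\Sigma)$ fix $\rho$. Extend it by the identity to an automorphism $\hat f$ of the double of $(\Sigma,\rho)$. Apply \eqref{glue}, taking for $I$ the image of $H^1(\Sigma,\partial\Sigma;\rho)$. Then $I/R=H$, while $I^\perp$ consists of classes supported in the other half, on which $\hat f$ acts trivially. Hence $\sn(\hat f)=\sn(f|H)$. On the other hand, $\mu(f)$ is the integral of $c$ over $M_f$, relative to a trivialisation pulled back from $\partial\Sigma$. The other half of $M_{\hat f}$ is a product and contributes nothing, so $\mu(f)=\langle c,[M_{\hat f}]\rangle$. By Proposition \ref{top} and density, $\sn=\mu$ on the kernel of $P_\rho\to\Gal(K)$.

A full global datum of genus $g$ with boundary $D$ gives a section $s$ of $P\to\Gal(K)$ fixing an element of $E$. After conjugating by $\Mod(\Sigma)$, this element is $\rho$. The defect is then
$$\zeta(1|H)\,\nu^{r(1-g)}\,\sn(s(\sigma))\,\mu(s(\sigma)),$$
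which does not depend on $s$ by what we have just shown.
\end{proof}

\section{Reduction to large genus and characteristic $0$}

In this section $\Gal(k)\simeq\Z_2$, and $k$ is of one of two kinds. If $k$ has characteristic $0$, we put $K=\bigcup_nk(\!(s^{1/n})\!)$. Otherwise $k$ is the union of the extensions of odd degree of $\F_q$. We then fix a lift $\varphi$ of $\Fr$ to the absolute Galois group of the unramified $p$-adic field with residue field $\F_q$, and we let $K$ be the fixed field of the Sylow $2$-subgroup of $\overline{\langle\varphi\rangle}$.

In both cases $K$ is an admissible henselian field of characteristic $0$, with residue field $k$ and $\Gal(K)=\Gal(k)$. We denote its valuation ring by $O$.

\subsection{Lifting a local datum}
Let $\kappa/k$ be finite, and let $L/K$ be the extension with residue field $\kappa$. We use the theorem of Katz and Gabber \cite[\S1.4]{katz}: every finite Galois representation of $\kappa(\!(t)\!)$ has a canonical extension to $\mathbb G_{m,\kappa}$ which is tame at $\infty$ and has the same image. This extension is compatible with homomorphisms of the target group. For a tame representation it is the one split by $\bar\kappa(t^{1/n})$, for some $n$ invertible in $\kappa$. In particular, symplectic sheaves extend to symplectic sheaves.

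\begin{lemma}\label{lift}
Let $V$ be a symplectic sheaf over $\kappa(\!(t)\!)$. There is a symplectic sheaf $\cW$ over $L(t)$, unramified at the Gauss valuation, whose reduction is isomorphic to $V$ over $\kappa(\!(t)\!)$.
\end{lemma}
\begin{proof}
If $V$ is tame, use $\Gal(\bar L(t^{1/n})/L(t))=\Gal(\bar\kappa(t^{1/n})/\kappa(t))$. We call this the Kummer lift.

Otherwise $k$ has characteristic $p$. Let $\Delta\subset\GSp_{2r}(\Lambda)$ be the image of the representation, and $\Delta_1$ that of wild inertia. Put $E=L(t)$ and let $E^h$ be its henselisation at the Gauss valuation. The Katz--Gabber extension gives $\rho^h:\Gal(E^h)\to\Gal(\kappa(t))\to\Delta$. We must extend $\rho^h$ to $\Gal(E)$. The Kummer lift does so modulo $\Delta_1$, and this already fixes the similitude character.

Filter the $p$-group $\Delta_1$ by subgroups normal in $\Delta$, with elementary abelian quotients $A$, and lift one step at a time. Since $\Gal(L)$ is a pro-$2$ group and $p$ is odd, Tsen's theorem shows that $E$ and $E^h$ have $p$-cohomological dimension at most $1$. So each step has a solution. On $\Gal(E^h)$ it differs from $\rho^h$ by a cocycle with values in $A$. It thus suffices to show that $H^1(E,A)\to H^1(E^h,A)$ is onto.

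Choose a finite Galois extension $E'/E$ which splits $A$ and $\mu_p$. As $H^2(E^h,-)$ vanishes on $p$-torsion modules, the surjection $\Ind_{E'}^EA\to A$ is onto on $H^1(E^h,-)$. By Shapiro's lemma and Kummer theory, we are reduced to the surjectivity of $E'^\times\to(E'\otimes_EE^h)^\times/p$. This follows from weak approximation, because the valuation has rank one and $p$-th powers are open in a henselian field of characteristic $0$.
\end{proof}

Given $\cW$, choose a finite set $Z$ of closed points of the disc $|t|<1$ over $L$, containing $0$ and all the points of this disc where $\cW$ ramifies. Take the henselisation of $\mathbb A^1_{O_L}$ at the origin of the special fibre, and let $\cY$ be the complement of the closure of $Z$ in it. The sheaf $\cW$ is lisse on $\cY$.

We have $H^3(\cY)=0$. Indeed, after extending scalars to the valuation ring of $\bar K$, the scheme $\cY$ has the same cohomology as its generic fibre, by local acyclicity of smooth morphisms. This fibre is a limit of affine curves over $\bar K$, and $\Gal(K)$ has cohomological dimension $1$.

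Choose a trivialisation $\tilde\beta$ on $\cY$. It restricts to a trivialisation $\beta$ over $\kappa(\!(t)\!)$. Restricting $(\cW,\tilde\beta)$ to the completions at the points of $Z$ gives a local datum $D_K$ over $K$.

Finally, let $A$ be the first cohomology group of the nearby cycles $R\Psi(j_*\cW)$, with supports in the geometric points over $\bar k$ of the origin. The cup product gives $A$ a $\sigma$-invariant symmetric form, possibly degenerate. We put
\begin{equation}\label{lambda}
\lambda=\zeta(\sigma|A/\rad A)\,\det(-\sigma|\rad A).
\end{equation}

By a \emph{lift} of $(Y,V)$ we mean a choice of $t$, $\cW$, the isomorphism of Lemma \ref{lift}, $Z$ and $\tilde\beta$ on each component of $Y$. We then write $\cY$ and $D_K$ for the disjoint unions, $A$ for the direct sum and $\lambda$ for the product.

\subsection{Lifting a global datum}
\begin{proposition}\label{smooth}
Let $(X,S,V,\beta)$ be a global datum over $k$ with $S\ne\emptyset$, and suppose that $\beta$ is induced by a lift of $(Y,V|_Y)$. For every large $g$, there is a full global datum of genus $g$ over $K$ with boundary $D_K$ and defect $\lambda\,\delta(X,V,\beta)$.
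\end{proposition}

\begin{proof}
By Krasner's lemma, an automorphism of $F_v$ close enough to the identity lifts to an automorphism of $(V_v,\beta_v)$. So we may assume that each chosen uniformiser $t$ is a rational function on $X$.

\medskip
{\bf A nodal curve.} On each connected component of $U$ choose a closed point $x$. Attach there a copy of $\PP^1_{k(x)}$ carrying the sheaf pulled back from $V_x$. Let $k'/k$ be a finite extension containing the fields $k(x)$, over which all the $V_x$ and $\Lambda(1)$ are trivial. Add a line $\PP^1_k$ carrying $V_0^{\oplus r}$, and attach each of the previous lines to it at points with residue field $k'$.

For each $h\in G$, identify two further points of $\PP^1_k$ with residue field $k'$, gluing the fibres by $h$. Then identify pairs of rational points of $\PP^1_k$ until the arithmetic genus is $g$.

We obtain a geometrically connected nodal curve $X_0$ and a symplectic sheaf on $X_0\setminus S$ with geometric monodromy group $G$. Let $N$ be the set of nodes and $n$ its degree over $k$. By Lemma \ref{constant}, the normalisation $\tilde X$ of $X_0$ has the same defect as $X$.

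\medskip
{\bf Patching.} The curve $X_0$, its sheaf, the sheaves $\cW$ and the sets $Z$ are defined over a complete discrete valuation ring $T\subset O$ with finite or equal-characteristic residue field, $K$ being algebraic over its fraction field. Choose a regular projective curve $\cX$ over $T$ with special fibre $X_0$ and smooth generic fibre \cite[Appendix B]{baker}. Lift the functions $t$ to $\cX$.

We apply field patching \cite[\S\S2--3]{hhk}. It says that a torsor under a finite \'etale group over the function field of $\cX$ is equivalent to the following data: torsors over the fraction fields of the completions of $\cX$ at the points of $S\cup N$ and along the components of $U_0=X_0\setminus(S\cup N)$, with isomorphisms along the branches.

Along $U_0$ and at $N$ we take the unique lisse lifts of our sheaf. At $v\in S$ we take $t^*\cW$. The field attached to a branch is complete and discretely valued. Over it the two sheaves are unramified with the same reduction, which gives the isomorphism.

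We get a symplectic sheaf at the generic point of $\cX$. By purity it is lisse on $\cU=\cX\setminus\mathcal Z$, where $\mathcal Z$ is the union of the horizontal curves through $S$ defined by the sets $Z$. Its isomorphism with $t^*\cW$ descends from the completion to the henselisation at $v$, since the fraction field of the latter is algebraically closed in that of the former.

Extend scalars to $O$. The punctured henselisations along $\mathcal Z$ are now identified with $\cY$, compatibly with the sheaves. The generic fibre $(X_K,V_K)$ is therefore a global datum with boundary $D_K$. It is full: the geometric $G$-cover of $\cU$ is normal and has a connected special fibre, hence a connected generic fibre. Moreover
\begin{equation}\label{chi}
\chi(X_K,\cO)=\chi(\tilde X,\cO)-n.
\end{equation}

{\bf The Chern--Simons term.} The trivialisation $\tilde\beta$ gives a class in $H^3(\cU,\cY)$. This group is $H^3(\cX,j_!\Z/2)$ by excision, since $\mathcal Z$ is finite over a henselian ring. The class restricts to those defining $\CS$ on $\tilde X$ and on $X_K$. The specialisation map $H^2(\bar X_0)\to H^2(\bar X_K)$ is the sum of the traces over the components. So the two invariants $\CS$ are equal.

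\medskip
{\bf The spinor norm.} Put $\Psi=R\Psi(j_*V_K)$, so that $H=H(V_K)=H^1(\bar X_0,\Psi)$, see \cite{sga7}. On $U_0$ we have $\Psi=V$. As $V_K$ has no geometric invariants, there is an exact sequence
$$0\to H^0(\bar U_0,V)\to A'\to H\to H^1(\bar U_0,V),\qquad A'=H^1_{S\cup N}(\bar X_0,\Psi).$$
The last map is the transpose of $H^1_c(\bar U_0,V)\to H$. Let $I$ be the image of the latter and $R=I\cap I^\perp$. Then $I^\perp$ is the image of $A'$.

The maps to $H$ preserve cup products. Hence $I/R$ is the space $H(V)$ of $\tilde X$, the space $I^\perp/R$ is $A'/\rad A'$, and $R=\rad A'/H^0(\bar U_0,V)$. Formula \eqref{glue} gives
$$L^*(V_K)=L^*(\tilde X,V)\,\zeta(\sigma|A'/\rad A')\,\det(-\sigma|\rad A').$$

Nearby cycles and their cup products are \'etale local. So $A'$ is the orthogonal sum of $A$ and of a term $A_x$ for each geometric node $x$. The stalk $R^1\Psi_x=V_x(-1)$ is generated by the Kummer class of a coordinate, and it injects into the $H^1$ of the punctured branches. Thus $A_x$ is the cokernel of the diagonal $V_x\to V_x\oplus V_x$. It maps to zero in $R^1\Psi_x$, so its form vanishes.

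The branches are defined over the residue field of the node, so $\bigoplus A_x\simeq\bigoplus V_x$ as Galois modules. The determinant of $-\sigma$ on this space is $\nu^{rn}$. Therefore $L^*(V_K)=L^*(\tilde X,V)\,\lambda\,\nu^{rn}$, and we conclude by \eqref{chi}.
\end{proof}

\section{The local constants}\label{constants}

\subsection{The case of characteristic $0$}
Over an admissible field $k$ of characteristic $0$, \emph{two global data with isomorphic non-empty boundaries have the same defect}. To see this, we may assume that $\Gal(k)=\Z_2$. Choose a lift of the common boundary. We may assume that it induces $\beta$, as changing $\beta$ affects both defects equally. Apply Proposition \ref{smooth} to both data with the same large $g$, and then Proposition \ref{large}(a).

For a non-empty local datum $D$, we define $e(D)$ as the defect of any global datum bounding $D$ over an admissible extension. One exists by Proposition \ref{large}(b).

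The choice does not matter, because two admissible extensions $k',k''$ lie in a third. Indeed, we may enlarge the three fields so that their Galois groups are $\Z_2$. Then $k'$ and $k''$ are regular over $k$. The generators above $\sigma$ define an automorphism of the domain $\bar k'\otimes_{\bar k}\bar k''$. Extend it to an algebraic closure of the fraction field and take its fixed field.

By construction, $e$ is an isomorphism invariant, it is multiplicative for disjoint unions, and the defect of a global datum with boundary $D$ is $e(D)$. It is multiplicative for direct sums by the last assertion of Proposition \ref{large}(b).

\subsection{The case of characteristic $p$}\label{finite}
First let $k$ be the union of the extensions of odd degree of $\F_q$. For a symplectic sheaf $V$ over $F=\kappa(\!(t)\!)$, choose a lift and let $\beta$ be the trivialisation it induces. We set
$$e(V,\beta)=\lambda\, e(D_K),$$
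with $\lambda$ as in \eqref{lambda}, and we give the other value to the other trivialisation. For any global datum with $S\neq\emptyset$, Proposition \ref{smooth} and the case of characteristic $0$ give
\begin{equation}\label{product}
\delta(X,V,\beta)=\prod_{v\in S}e(V_v,\beta_v).
\end{equation}

In this formula the lifts at the different places can be chosen independently. By the Katz--Gabber theorem, every $(F,V)$ occurs at a place of some global datum. Changing the lift at that place only, we see that $e(V,\beta)$ does not depend on the lift. It is thus an isomorphism invariant.

Adding an unramified point to $S$ in \eqref{product} proves (ii), and then \eqref{product} also holds for $S=\emptyset$. To prove (iii), take lifts of $V$ and $V'$ with the same $t$ and $Z$ and use their direct sum: both $\lambda$ and $e(D_K)$ are multiplicative.

Over $\F_q$ itself, we define $e(V,\beta)$ by extending scalars to the field just considered and taking the product over the components. This extension is admissible, so (i), (ii) and (iii) follow. From now on $k=\F_q$.

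\subsection{Root numbers}
Let $\varepsilon_0$ be Deligne's modified local constant, which is defined modulo $\ell$ \cite[\S\S5--6]{deligne1}. The root number of $V$ is
$$w(V)=\varepsilon_0(V,\psi,dx)\,\det(-\Fr|V^I)^{-1},$$
where $I$ is the inertia group and $dx$ is self-dual for the additive character $\psi$. Since $\det V=\Lambda(r)$, it does not depend on $\psi$ and equals $1$ for unramified $V$. For a global datum the contributions of $H^0$ and $H^2$ cancel, so Deligne's product formula \cite[\S7]{deligne1} reads
\begin{equation}\label{root}
\det(-\Fr|H(V))=\prod_{v\in S}w(V_v).
\end{equation}

Let $a$ be a non-square. Put $w'(V)=1$ if $e(V^a,\beta)=e(V,\beta)$, and $w'(V)=-1$ otherwise. We must show that $w'=w$; this will prove in passing that $w=\pm1$. Scaling a symmetric form by $a$ multiplies $\zeta(g)$ by $a$ exactly when $\det(-g)=-1$. So by (i), $w'$ also satisfies \eqref{root}. By the Katz--Gabber theorem, it is then enough to treat a tame $V$. Let $n$ be the order of the image of inertia and $Q$ the cardinality of the residue field.

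\begin{lemma}\label{gauss}
For tame $V$, the number $w(V)$ depends only on the matrices of Frobenius and of a generator of inertia, and on $Q$ modulo $2n\ell$.
\end{lemma}
\begin{proof}
Take $\psi$ trivial on the maximal ideal but not on the integers. Consider the Frobenius orbits of characters $\chi$ of inertia occurring in $V\otimes\bar\Lambda$, with multiplicity. An orbit of length $f$ gives a Gauss sum over $\F_{Q^f}$. By \cite[\S5]{deligne1}, $\varepsilon_0$ is $Q^{-r}$ times the product of these sums, up to a sign depending only on the lengths $f$.

Let $m$ be the order of $\chi$. The characters with $m\le 2$ have even multiplicity, as $V$ is symplectic, and the trivial one has Gauss sum $-1$. A pair of mutually inverse non-trivial orbits contributes $\chi(-1)Q^f=(-1)^{(Q^f-1)/m}Q^f$. There remain the orbits which are their own inverse and have $m>2$. For these, $m$ divides $Q^{f/2}+1$, and by Stickelberger's formula the Gauss sum is $(-1)^{(Q^{f/2}+1)/m}Q^{f/2}$. All these values are determined by $m$ and $Q$ modulo $2n\ell$.
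\end{proof}

Use the Kummer lift of $V$, with $Z=\{0\}$. It is tame along a relative divisor, so its nearby cycles are $j_*V$, see \cite{sga7}. Hence $A=0$ and $\lambda=1$, for $V$ as well as for $V^a$.

This lift is defined over the fixed field of $\varphi$. By Proposition \ref{large}(b), it bounds a global datum $(X',V')$ over a field whose Galois group is generated by an element $\varphi'$ above $\varphi$. The definition of $e$ gives
$$w'(V)=\det(-\varphi'|H(V')).$$

Spread $(X',V')$ and its tangential base points out over a normal scheme of finite type over $\Z[1/2n\ell]$. Shrink it so that $H(V')$ forms a lisse sheaf compatible with base change. By Chebotarev's theorem there is a closed point whose Frobenius acts like $\varphi'$, up to conjugation, on $H(V')$, on $\mu_{2n\ell}$, and on the tangential base points with their fibres. The sheaf above this point has a single boundary place. Its root number is $w(V)$ by Lemma \ref{gauss}. Applying \eqref{root} to it gives $\det(-\varphi'|H(V'))=w(V)$, which proves (iv).

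\subsection{End of the proofs}\label{end}
For $r=1$ we set $e(V,\beta)=e(V\oplus V_0,\beta+\beta_0)$, with $\beta_0$ unramified. Then (i) follows from Lemma \ref{constant}, and (ii) and (iv) are inherited from rank $4$. For $r\ge2$, properties (ii) and (iii) show that adding $V_0^{\oplus2}$ or $V_0^{\oplus3}$ does not change $e$. Hence neither does adding $V_0$. So (iii) extends to all ranks, and Theorem \ref{main} is proved.

\begin{proof}[Proof of Corollary \ref{twists}]
Let $f:X_\eta\to X$ be the double cover defined by $\eta$. Let $V^2$ be $V$ with its pairing doubled, and choose a trivialisation $b$ for it on $U$. The space $H(f^*V^2)$ is the orthogonal sum of $H(V)$ and $H(V\otimes\eta)$, scaled by $4$. So $L^*(f^*V^2)=L^*(V)L^*(V\otimes\eta)$. Moreover $\chi(X_\eta,\cO)=2\chi(X,\cO)-d/2$. Apply \eqref{pure} to $f^*V^2$ and $f^*b$. The boundary above $S$ depends only on the $\eta_v$, and the result follows.
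\end{proof}

\begin{remark}
The constants $e$ carry more information than root numbers. Let $\chi:k^\times\to\Lambda^\times$ satisfy $\chi^2\ne1$. Let $\mathcal L$ be the Kummer sheaf on $\PP^1\setminus\{0,1,\infty\}$ with trace function $\chi(x(1-x))$, and put $V=\mathcal L\oplus\mathcal L^\vee(1)$. Pull a trivialisation $b$ back from $\Gm$ by $x\mapsto x(1-x)$. The local data at $0$ and $1$ are then isomorphic, so their constants cancel in \eqref{pure}. We obtain
$$e(V_\infty,b_\infty)=q\sum_{x\neq0,1}\chi(x(1-x))\quad\text{in }\Lambda^\times/2.$$
This constant is $q$ times a Jacobi sum, whereas $w(V_\infty)=1$.
\end{remark}

\end{document}
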